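# Optimal bounds for weak Sylvester equations and for the rotation of spectral subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grubišić and Veselić solved the weak Sylvester equation $H^{1/2}TM^{-1/2}-H^{-1/2}TM^{1/2}=F$ for spectra separated by one or two gaps, and deduced bounds on the rotation of spectral subspaces under form perturbations. We allow arbitrarily interlaced spectra and find the optimal constant for every value of the relative gap. We then determine the exact worst-case rotation of spectral subspaces, by means of a nonlinear version of Bohr's inequality. The same method solves the subspace perturbation problem of Kostrykin, Makarov and Motovilov. If two spectral components are at distance $d$ and $\|V\|<d/2$, the spectral subspaces rotate by at most $\pi\|V\|/(2d)$, and this bound is attained.

## 1. Introduction

### 1.1 Setting

Hilbert spaces are complex, and inner products are linear in the second argument. A *positive* operator $H$ is self-adjoint, nonnegative and injective. Neither $H$ nor $H^{-1}$ need be bounded. We write $E_H$ for its spectral measure, $\sigma_+(H)=\operatorname{spec}(H)\cap(0,\infty)$, $h(x,y)=\langle H^{1/2}x,H^{1/2}y\rangle$ and $h[x]=h(x,x)$. Likewise $m$ is the form of $M$.

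Grubišić and Veselić [GV] study the weak Sylvester equation
$$
\langle H^{1/2}x,TM^{-1/2}y\rangle-\langle H^{-1/2}x,TM^{1/2}y\rangle=\langle x,Fy\rangle ,\tag{1}
$$
where $x\in \mathcal D(H^{1/2})\cap \mathcal D(H^{-1/2})$ and $y\in \mathcal D(M^{1/2})\cap \mathcal D(M^{-1/2})$. They apply it to forms with a common domain that satisfy
$$
|h(x,y)-m(x,y)|\le\eta\sqrt{h[x]\,m[y]} .\tag{2}
$$

Throughout we put
$$
\eta=2\sinh(\varepsilon/2),\qquad \gamma=2\sinh(\delta/2).
$$
We write $H\sim_\varepsilon M$ if the form domains agree and $e^{-\varepsilon}h\le m\le e^{\varepsilon}h$. By Lemma 8 below, this is equivalent to (2).

Sets $X,Y\subset(0,\infty)$ are *$\delta$-separated* if $|\log(\lambda/\mu)|\ge\delta$ for all $\lambda\in X$, $\mu\in Y$. Equivalently, the relative gap $\inf|\lambda-\mu|/\sqrt{\lambda\mu}$ of [GV] is at least $\gamma$.

By $|||\cdot|||$ we mean the operator norm, or any symmetric norm whose unit ball is sequentially closed in the weak operator topology. This is property $(\mathcal P)$ of [GV]. All Schatten and Ky Fan norms have it.

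### 1.2 The best previous results

**The equation.** The main theorem of [GV] (Theorems 2.1, 2.2 and 2.8) assumes that $M$ is bounded and invertible, with spectrum entirely below that of $H$. It gives a unique solution with $|||T|||\le|||F|||/\gamma$, which is sharp for that arrangement. If the spectrum of $M$ lies in one gap of the spectrum of $H$, the operator norm is bounded by a sum of two such terms (Theorem 2.4).

For interlaced spectra, [GV] treats only the Hilbert–Schmidt norm and leaves the other norms as an open problem in its Section 6. For matrices with interlaced spectra, Li [Li] proved a bound in all unitarily invariant norms, with constant $\pi/2$ divided by a relative gap.

**Form perturbations.** Under (2), Theorems 3.2 and 3.3 of [GV] bound the difference of spectral projections by $\eta/\gamma$ for one common spectral gap. For two common gaps of relative width $\gamma$, the bound is $2\eta/\gamma$.

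**Bounded perturbations.** Let $A$ and $V$ be self-adjoint, with $V$ bounded, and let $\operatorname{dist}(X,Y)\ge d$. Bhatia, Davis and McIntosh [BDM] proved the estimate that, with Sz.-Nagy's value of the constant, reads
$$
\|E_A(X)E_{A+V}(Y)\|\le\frac\pi2\frac{\|V\|}{d}.\tag{3}
$$
McEachin [Mc] showed that $\pi/2$ cannot be lowered.

Now let $\operatorname{spec}A=X\cup Y$. The *subspace perturbation problem* of Kostrykin, Makarov and Motovilov [KMM] asks whether the maximal angle between the unperturbed and perturbed spectral subspaces is less than $\pi/2$ whenever $\|V\|<d/2$. They proved this for $\|V\|<2d/(2+\pi)$. After several improvements, including [AM], the best result known to me is Seelmann's condition $\|V\|<0.4548\ldots d$ [S2, S3]. The angle was known to be at most $\pi/4$ for $\|V\|\le d/\pi$ [AM, S1].

### 1.3 New results

Put
$$
C(\delta)=\frac2\pi\sum_{n=1,3,5,\dots}\frac1{n\sinh(n\delta/2)} .
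$$
For $n>1$, the ratio $\sinh(\delta/2)/\sinh(n\delta/2)$ decreases strictly from $1/n$ to $0$. Hence
$$
\gamma\,C(\delta)\ \text{ decreases strictly from }\pi/2\text{ to }4/\pi\ \text{ as }\delta\text{ goes from }0\text{ to }\infty.\tag{4}
$$

**Theorem 1.** *Let $H,M$ be positive operators, possibly on different spaces, with $\sigma_+(H)$ and $\sigma_+(M)$ $\delta$-separated, $\delta>0$. For every bounded $F$, equation (1) has a unique bounded solution $T$, and*
$$|||T|||\le C(\delta)\,|||F|||.$$
*For every $\delta$, the constant is attained in the operator norm. It cannot be lowered even for matrices.*

This settles the problem left open in [GV]. Since $C(\delta)<\pi/(2\gamma)<\pi/(2\delta)$, it also improves the matrix bound with constant $\pi/2$, whether the gap is measured by $\gamma$ or by $\delta$.

The Sylvester equation leads to the subspace bound $C(\delta)\eta$, which says nothing once $\eta\ge\pi\gamma/4$. The optimal bound is nonlinear. Let $\mathcal E_a$ be the open ellipse with foci $\pm1$ and semi-axes $\cosh(a/2)$ and $\sinh(a/2)$. Let $\psi_a$ be its conformal map onto the unit disc with $\psi_a(0)=0$ and $\psi_a'(0)>0$. For $0<\varepsilon<\delta$, define $\Theta(\varepsilon,\delta)\in(0,\pi/2)$ by
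$$
\psi_\varepsilon\big(\sin\Theta(\varepsilon,\delta)\big)=\psi_\delta(1).
$$
Section 3 gives an explicit formula for $\Theta$ and proves that
$$
\Theta(\varepsilon,\delta)\le\frac\pi2\,\frac{C(\delta)}{C(\varepsilon)}<\frac\pi2\,\frac\eta\gamma .\tag{5}
$$

**Theorem 2.** *Let $H\sim_\varepsilon M$, and let $X,Y$ be $\delta$-separated Borel sets, where $0<\varepsilon<\delta$. Then*
$$
\|E_H(X)E_M(Y)\|\le\sin\Theta(\varepsilon,\delta)<\sin\Big(\frac\pi2\frac\eta\gamma\Big).
$$
*If $\sigma_+(H)\cup\sigma_+(M)\subset X\cup Y$, the same bound holds for $\|E_H(X)-E_M(X)\|$. In both statements, the value $\sin\Theta(\varepsilon,\delta)$ is attained for all $0<\varepsilon<\delta$.*

Thus the condition $\eta<\gamma$, which [GV] requires for a single gap, suffices for any number of gaps. The next theorem assumes nothing about the spectrum of $M$. Put $X_\varepsilon=\{\mu>0:\inf_{\lambda\in X}|\log(\mu/\lambda)|\le\varepsilon\}$.

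**Theorem 3.** *Let $\sigma_+(H)=X\cup Y$ with $X,Y$ $\delta$-separated, and let $H\sim_\varepsilon M$ with $0<\varepsilon<\delta/2$. Then $\sigma_+(M)\subset X_\varepsilon\cup Y_\varepsilon$ and*
$$
\arcsin\|E_H(X)-E_M(X_\varepsilon)\|\le\tfrac12\Theta(2\varepsilon,\delta)<\frac\pi4\,\frac{\sinh\varepsilon}{\sinh(\delta/2)} .
$$
*The value $\frac12\Theta(2\varepsilon,\delta)$ is attained for all $0<\varepsilon<\delta/2$.*

**Theorem 4.** *Let $A$ be self-adjoint, let $V$ be bounded and self-adjoint, and let $X,Y\subset\mathbb R$ be Borel sets with $\operatorname{dist}(X,Y)\ge d>0$.*

*(a) If $\|V\|<d$, then*
$$\|E_A(X)E_{A+V}(Y)\|\le\sin\Big(\frac\pi2\frac{\|V\|}d\Big).$$

*(b) If $\operatorname{spec}A=X\cup Y$ and $\|V\|<d/2$, and $X'$ is the closed $\|V\|$-neighbourhood of $X$, then*
$$\arcsin\|E_A(X)-E_{A+V}(X')\|\le\frac\pi2\frac{\|V\|}d<\frac\pi4 .$$

*Both bounds are attained for every admissible value of $\|V\|/d$.*

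Part (a) improves (3). Part (b) solves the subspace perturbation problem and gives the optimal bound on the angle.

The ranges in Theorems 2–4 are maximal. At $\varepsilon=\delta$ or $\|V\|=d$, one-dimensional examples give a product of norm $1$. At $\varepsilon=\delta/2$ or $\|V\|=d/2$, the two spectral components can merge.

**Methods and credit.** Theorem 1 uses the Fourier method of [BDM] with an extremal kernel of the type found by Sz.-Nagy [SN]. Comparison with an extremal function by counting zeros is a classical approach to inequalities of Bohr type; compare [Hö]. The reflection argument of Section 6 goes back to Davis and Kahan [DK]; see also [AM, S1]. The main new step is to reduce the subspace problem to the two *nonlinear* scalar inequalities of Proposition 7.

## 2. Proof of Theorem 1

**The kernel.** Let $r(s)=1/(2\sinh(s/2))$ and $a_j=j+\frac12$, so that $r(s)=\sum_{j\ge0}e^{-a_js}$ for $s>0$. Define
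$$
g(t)=-2i\sin(\delta t)\sum_{j\ge0}\frac1{2\sinh(a_j\delta)}\,\frac{a_j}{\pi(a_j^2+t^2)} .
$$
The sum is positive and integrable. Since $\int_{\mathbb R}\frac{a}{\pi(a^2+t^2)}e^{ist}dt=e^{-a|s|}$, we get
$$
\int_{\mathbb R} g(t)e^{ist}dt=\sum_{j\ge0}\frac{e^{-a_j|s-\delta|}-e^{-a_j|s+\delta|}}{2\sinh(a_j\delta)}=r(s)\qquad(|s|\ge\delta).\tag{6}
$$
The function $g$ is odd, and $|g(t)|=ig(t)\operatorname{sgn}\sin\delta t$. The series $\operatorname{sgn}\sin t=\frac4\pi\sum_{n=1,3,\dots}\frac{\sin nt}n$ has uniformly bounded partial sums. Dominated convergence and (6) give
$$
\|g\|_{L^1}=\frac4\pi\sum_{n=1,3,\dots}\frac{r(n\delta)}n=C(\delta).
$$

**Existence and uniqueness.** Define, as a strong integral,
$$\mathcal G(F)=\int_{\mathbb R} g(t)H^{it}FM^{-it}\,dt .$$
Suppose first that $\log H$ and $\log M$ are bounded, and let $\mathcal L(T)=H^{1/2}TM^{-1/2}-H^{-1/2}TM^{1/2}$.

If both spectra are finite, $\mathcal L$ multiplies the block $E_H(\{\lambda\})TE_M(\{\mu\})$ by $1/r(\log(\lambda/\mu))$. By (6), $\mathcal G$ multiplies it by $r(\log(\lambda/\mu))$. Hence $\mathcal G=\mathcal L^{-1}$. If the spectra are not finite, approximate $H$ and $M$ in norm by operators with finite spectra contained in the original ones. The corresponding maps $\mathcal L$ and $\mathcal G$ converge in norm, so again $\mathcal G=\mathcal L^{-1}$.

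In general, put $E_n=E_H([1/n,n])$ and $E_n'=E_M([1/n,n])$. These projections tend strongly to the identity. A bounded $T$ satisfies (1) if and only if, for every $n$, the operator $E_nTE_n'$ satisfies the restricted equation with right side $E_nFE_n'$. By the bounded case, this means $E_nTE_n'=E_n\mathcal G(F)E_n'$ for all $n$, that is, $T=\mathcal G(F)$.

**The bound.** The map $t\mapsto H^{it}FM^{-it}$ is strongly continuous. So $\mathcal G(F)$ is the strong limit of a sequence of finite sums $\sum_j\alpha_jH^{it_j}FM^{-it_j}$ with $\sum_j|\alpha_j|\le\|g\|_{L^1}$. Therefore $|||T|||\le C(\delta)|||F|||$.

**Optimality.** Let $D=-i\,d/dt$ on $L^2(\mathbb R/2\pi\mathbb Z)$. Let $H$ and $M$ be the parts of $e^{\delta D}$ on the odd and the even frequencies, respectively. Let $F$ be multiplication by $\operatorname{sgn}\sin t$. It maps even frequencies to odd ones, and $\|F\|=1$.

The matrix entries of the solution are $T_{jk}=r((j-k)\delta)F_{jk}$. Thus $T$ is multiplication by the continuous function
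$$-\frac{4i}\pi\sum_{n=1,3,\dots}\frac{r(n\delta)}n\cos nt .$$
Its modulus is $\pi$-periodic and equals $C(\delta)$ at $0$. Hence $\|T\|=C(\delta)$.

Compressing to the frequencies $|j|\le n$ gives matrix equations with $\|F_n\|\le1$ and $\|T_n\|\to C(\delta)$. ∎

## 3. The conformal map of the ellipse

The cosine maps the strip $|\operatorname{Im}z|<a/2$ onto $\mathcal E_a$, and maps each boundary line onto $\partial\mathcal E_a$. Since this boundary is an analytic curve, $\psi_a$ extends conformally to a neighbourhood of $\overline{\mathcal E_a}$. By symmetry, $\psi_a$ is odd, is real and increasing on the real axis, and preserves the sign of the imaginary part.

For $\varepsilon<\delta$ we have $\mathcal E_\varepsilon\subsetneq\mathcal E_\delta$, and Schwarz's lemma gives $0<\psi_\delta(1)<\psi_\varepsilon(1)$. So $\Theta=\Theta(\varepsilon,\delta)$ is well defined.

We use H. A. Schwarz's classical formula (see [Sz]):
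$$
\psi_a(\sin z)=\sqrt{k_a}\,\operatorname{sn}(2K_az/\pi;\,k_a).
$$
Here $k_a$ is the elliptic modulus with nome $e^{-2a}$, and $K_a$ is the corresponding complete elliptic integral. In particular $\psi_a(1)=\sqrt{k_a}$, and
$$\operatorname{sn}(2K_\varepsilon\Theta/\pi;\,k_\varepsilon)=\sqrt{k_\delta/k_\varepsilon}.$$

Combine $(\operatorname{sn}')^2=(1-\operatorname{sn}^2)(1-k^2\operatorname{sn}^2)$ with the identity $(k-s)(1-ks)=k(1-s)^2-(1-k)^2s$. This gives
$$
(1-\zeta^2)\,\psi_a'(\zeta)^2=b_a^2\Big[c_a^2\big(1-\psi_a(\zeta)^2\big)^2-\psi_a(\zeta)^2\Big],\tag{7}
$$
where $b_a=2K_a(1-k_a)/\pi$ and $c_a=\sqrt{k_a}/(1-k_a)$. Note that $c_\varepsilon>c_\delta$.

Define
$$
w(z)=\psi_\delta(\cos z),\qquad u(z)=\psi_\varepsilon^{-1}(w(z)).\tag{8}
$$
These functions have the following properties.

* They are holomorphic near the closed strip $|\operatorname{Im}z|\le\delta/2$, even, and real on $\mathbb R$.
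* They change sign under $z\mapsto z+\pi$.
* On the lines $\operatorname{Im}z=\pm\delta/2$ we have $|w|=1$ and $u\in\partial\mathcal E_\varepsilon$.
* The zeros of $u$ in the strip are those of $\cos z$, and they are simple.
* $u(0)=\sin\Theta$.

**Lemma 5.** *We have $\operatorname{artanh}\psi_\delta(1)=\frac\pi2C(\delta)$ for every $\delta>0$, and (5) holds.*

*Proof.* In the open strip, the symmetries of $w$ give $\operatorname{artanh}w(z)=\sum_{n=1,3,\dots}\alpha_n\cos nz$ with real $\alpha_n$. The imaginary part at $z=t+iy$ is $-\sum\alpha_n\sinh(ny)\sin nt$. It is bounded in modulus by $\pi/4$, and it tends to $-\frac\pi4\operatorname{sgn}\sin t$ as $y\uparrow\delta/2$. Comparing Fourier coefficients gives $\alpha_n\sinh(n\delta/2)=1/n$. Setting $z=0$ proves the first claim.

Now let $\tau(\theta)=\operatorname{artanh}\psi_\varepsilon(\sin\theta)$ on $[0,\pi/2]$. This function is increasing. By (7),
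$$\tau'(\theta)^2=b_\varepsilon^2\big[c_\varepsilon^2-\tfrac14\sinh^2 2\tau(\theta)\big],$$
so $\tau'$ decreases and $\tau$ is concave. Since $\tau(0)=0$,
$$\tfrac\pi2C(\delta)=\tau(\Theta)\ge\tfrac{2\Theta}\pi\,\tau(\pi/2)=\Theta\,C(\varepsilon).$$
Finally, $\gamma C(\delta)<\eta C(\varepsilon)$ by (4). ∎

## 4. Two nonlinear Bohr inequalities

For an integer $N\ge1$, let $\mathcal T_N$ be the set of finite sums
$$f(z)=\sum_{n\in\mathbb Z,\ |n|\ge N}\beta_ne^{inz/N}$$
that are real on $\mathbb R$. They have period $2\pi N$ and no frequencies in $(-1,1)$. The next lemma is a case of the Sturm–Hurwitz theorem.

**Lemma 6.** *Let $f\in\mathcal T_N$, and let $u_*:\mathbb R\to\mathbb R$ be continuous with $u_*(t+\pi)=-u_*(t)$. Then $u_*-f$ has at least $2N$ distinct zeros on $\mathbb R/2\pi N\mathbb Z$.*

*Proof.* Both functions are orthogonal to $e^{int/N}$ for $|n|<N$. For $u_*$, this follows by shifting the integral by $\pi$, since $e^{i\pi n/N}\neq-1$.

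Suppose there are fewer than $2N$ zeros. Then $u_*-f$ changes sign at an even number of points $t_1,\dots,t_{2j}$, with $0\le j<N$. The product $\prod_{l=1}^{2j}\sin\frac{t-t_l}{2N}$ changes sign at exactly these points, so it is not orthogonal to $u_*-f$. But it is a linear combination of the $e^{int/N}$ with $|n|\le j$, a contradiction. ∎

**Proposition 7.** *Let $f\in\mathcal T_N$.*

*(a) If $0<v<1$ and $f^2+(f'/v)^2\le1$ on $\mathbb R$, then $|f|\le\sin(\pi v/2)$ on $\mathbb R$.*

*(b) If $0<\varepsilon<\delta$ and $f(t+i\delta/2)\in\overline{\mathcal E_\varepsilon}$ for all real $t$, then $|f|\le\sin\Theta(\varepsilon,\delta)$ on $\mathbb R$.*

*Proof.* Let $s$ be the asserted bound, and suppose $\max_{\mathbb R}|f|>s$. The hypotheses are invariant under real translations and under $f\mapsto-f$, so we may assume $f(0)=\max_{\mathbb R}|f|$. Put $f_0=\lambda f$ with $\lambda=s/f(0)<1$. Then $f_0(0)=s$ and $f_0'(0)=0$.

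(a) Let $\Phi$ be the $2\pi$-periodic function with
$$\Phi(t)=v(\pi/2-|t|)\qquad(|t|\le\pi),\tag{9}$$
and let $u_*=\sin\Phi$. Then $u_*(t+\pi)=-u_*(t)$ and $u_*(0)=s$. On $I_j=[j\pi,(j+1)\pi]$, with one-sided derivatives at the endpoints,
$$u_*'=(-1)^{j+1}v\sqrt{1-u_*^2},\qquad\text{whereas}\qquad |f_0'|<v\sqrt{1-f_0^2}.$$
So at every zero of $u_*-f_0$ in $I_j$, the derivative of $u_*-f_0$ is nonzero and has sign $(-1)^{j+1}$. Two consecutive simple zeros would have derivatives of opposite signs. Hence each closed interval $I_j$ contains at most one zero.

The circle $\mathbb R/2\pi N\mathbb Z$ consists of $2N$ such intervals, and the zero $t=0$ belongs to two of them. There are therefore at most $2N-1$ zeros, contradicting Lemma 6.

(b) Take $u$ from (8). The map $z\mapsto e^{iz/N}$ identifies the strip $|\operatorname{Im}z|\le\delta/2$, modulo $2\pi N$, with a closed annulus.

On the boundary of this annulus, $u$ takes values in $\partial\mathcal E_\varepsilon$. Since $f(\bar z)=\overline{f(z)}$ and $\lambda<1$, the boundary values of $\rho f_0$ lie in the open ellipse $\mathcal E_\varepsilon$ for all $\rho\in[0,1]$. Thus $u-\rho f_0$ never vanishes on the boundary.

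By the argument principle, $u-f_0$ has as many zeros in the annulus as $u$, namely $2N$ counted with multiplicity. The point $0$ is a multiple zero, because $u(0)=s$ and $u'(0)=0$. So there are at most $2N-1$ distinct real zeros, again contradicting Lemma 6. ∎

## 5. The upper bounds in Theorems 2 and 4(a)

### 5.1 Rounding the spectra

Let $A,B$ be self-adjoint operators on one space, and let $X,Y\subset\mathbb R$ be Borel sets at distance at least $1$. Then $\|E_A(X)E_B(Y)\|$ is the supremum of $\operatorname{Re}\langle x,y\rangle$ over unit vectors
$$x\in\operatorname{Ran}E_A(X\cap[-R,R]),\qquad y\in\operatorname{Ran}E_B(Y\cap[-R,R]),\qquad R>0 .$$
(If either projection is zero, there is nothing to prove.) Fix such $x$ and $y$.

By the functional calculus, put $A_N=\lfloor NA\rfloor/N$ and $B_N=\lfloor NB\rfloor/N$. They have the same domains as $A$ and $B$, and
$$0\le A-A_N\le1/N,\qquad 0\le B-B_N\le 1/N.\tag{10}$$
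Define
$$
\varphi(z)=\langle e^{i\bar zA_N}x,\,e^{izB_N}y\rangle,\qquad f(z)=\tfrac12\big(\varphi(z)+\overline{\varphi(\bar z)}\big).
$$
The vectors $x$ and $y$ are finite sums of eigenvectors of $A_N$ and $B_N$, respectively. Also, $|a-b|\ge1$ implies $|\lfloor Na\rfloor-\lfloor Nb\rfloor|\ge N$. Therefore
$$f\in\mathcal T_N,\qquad f(0)=\operatorname{Re}\langle x,y\rangle .$$

### 5.2 The bound in Theorem 4(a)

Scale so that $d=1$, and take $B=A+V$. By (10), $\|B_N-A_N\|\le v:=\|V\|+1/N$, and $v<1$ for large $N$.

For real $t$, put $y(t)=e^{-itA_N}e^{itB_N}y$. Then $\|y(t)\|=1$ and
$$y'(t)=ie^{-itA_N}(B_N-A_N)e^{itB_N}y,$$
so $\|y'(t)\|\le v$. We have $f(t)=\operatorname{Re}\langle x,y(t)\rangle$ and $\operatorname{Re}\langle y(t),y'(t)\rangle=0$. Hence
$$
|f'(t)|=\big|\operatorname{Re}\langle x-f(t)y(t),\,y'(t)\rangle\big|\le v\,\|x-f(t)y(t)\|=v\sqrt{1-f(t)^2}.
$$
Proposition 7(a) gives $\operatorname{Re}\langle x,y\rangle\le\sin(\pi v/2)$. Let $N\to\infty$. ∎

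### 5.3 The bound in Theorem 2

Let
$$S_\varepsilon(\alpha)=\big(\cosh^2(\varepsilon/2)\cos^2\alpha+\sinh^2(\varepsilon/2)\sin^2\alpha\big)^{1/2}.$$
This is the support function of the ellipse: $\zeta\in\overline{\mathcal E_\varepsilon}$ if and only if $\operatorname{Re}(e^{i\alpha}\zeta)\le S_\varepsilon(\alpha)$ for all real $\alpha$.

**Lemma 8.** *If $H\sim_\varepsilon M$, then for all real $\alpha$ and all $\xi,\zeta$ in the form domain,*
$$
|e^{i\alpha}h(\xi,\zeta)+e^{-i\alpha}m(\xi,\zeta)|\le2S_\varepsilon(\alpha)\sqrt{h[\xi]\,m[\zeta]}.\tag{11}
$$
*Moreover, $H\sim_\varepsilon M$ is equivalent to (2).*

*Proof.* Complete the form domain in the inner product $h$. There $m(\xi,\zeta)=h(\xi,G\zeta)$ for a self-adjoint $G$ with $e^{-\varepsilon}\le G\le e^\varepsilon$. The left side of (11) equals
$$\big|h\big(\xi,(e^{i\alpha}G^{-1/2}+e^{-i\alpha}G^{1/2})\,G^{1/2}\zeta\big)\big|,$$
and $h[G^{1/2}\zeta]=m[\zeta]$. For $|s|\le\varepsilon$,
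$$|e^{i\alpha-s/2}+e^{-i\alpha+s/2}|=2\,|\cosh(s/2)\cos\alpha-i\sinh(s/2)\sin\alpha|\le2S_\varepsilon(\alpha).$$
The spectral theorem now gives (11).

The case $\alpha=\pi/2$ is (2). Conversely, (2) with $x=y\ne0$ says that $|\log(m[x]/h[x])|\le\varepsilon$. ∎

Apply §5.1 to $A=\delta^{-1}\log H$ and $B=\delta^{-1}\log M$, with the sets $\delta^{-1}\log X$ and $\delta^{-1}\log Y$. Put $H_N=e^{\delta A_N}$ and $M_N=e^{\delta B_N}$. Their forms satisfy $e^{-\delta/N}h\le h_N\le h$ and $e^{-\delta/N}m\le m_N\le m$. Hence $H_N\sim_{\varepsilon'}M_N$ with $\varepsilon'=\varepsilon+\delta/N$.

For real $t$, set
$$\xi=H_N^{-1/2}e^{itA_N}x\in\mathcal D(H_N),\qquad \zeta=M_N^{-1/2}e^{itB_N}y\in\mathcal D(M_N).$$
Then $h_N[\xi]=m_N[\zeta]=1$, and
$$
\varphi(t+i\delta/2)=\langle H_N\xi,\zeta\rangle=h_N(\xi,\zeta),\qquad
\varphi(t-i\delta/2)=\langle \xi,M_N\zeta\rangle=m_N(\xi,\zeta).
$$
By (11), for every $\alpha$,
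$$
\operatorname{Re}\big(e^{i\alpha}f(t+i\delta/2)\big)=\tfrac12\operatorname{Re}\big(e^{i\alpha}h_N(\xi,\zeta)+e^{-i\alpha}m_N(\xi,\zeta)\big)\le S_{\varepsilon'}(\alpha).
$$
So $f(t+i\delta/2)\in\overline{\mathcal E_{\varepsilon'}}\subset\kappa_N\overline{\mathcal E_\varepsilon}$, where $\kappa_N=\sinh(\varepsilon'/2)/\sinh(\varepsilon/2)\to1$.

Proposition 7(b), applied to $f/\kappa_N$, gives $\operatorname{Re}\langle x,y\rangle\le\kappa_N\sin\Theta(\varepsilon,\delta)$. Letting $N\to\infty$ proves the first assertion of Theorem 2. The second follows from the standard identity for orthogonal projections
$$
\|P-Q\|=\max\{\|PQ^\perp\|,\|P^\perp Q\|\},\qquad P^\perp=I-P.\tag{12}
$$
∎

## 6. The upper bounds in Theorems 3 and 4(b)

**Lemma 9.** *Let $(Q_t)_{0\le t\le1}$ be a norm-continuous path of orthogonal projections with $Q_0=P$. Suppose $2\|PQ_tP^\perp\|\le\sin\beta$ for all $t$, where $0\le\beta<\pi/2$. Then $\arcsin\|P-Q_1\|\le\beta/2$.*

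*Proof.* Put $\theta_t=\arcsin\|P-Q_t\|$ and $L=PQ_tP^\perp$. With $Z_1=PQ_t^\perp P$ and $Z_2=P^\perp Q_tP^\perp$, we have
$$LL^*=Z_1-Z_1^2,\qquad L^*L=Z_2-Z_2^2 .$$
By (12), $\sin^2\theta_t=\max\{\|Z_1\|,\|Z_2\|\}$, and this number belongs to the spectrum of $Z_1$ or of $Z_2$. Hence $\|L\|^2\ge\sin^2\theta_t\cos^2\theta_t$, and so $\sin2\theta_t\le\sin\beta$.

Thus $\theta_t$ avoids the nonempty interval $(\beta/2,\ \pi/2-\beta/2)$. It is continuous and $\theta_0=0$, so $\theta_1\le\beta/2$. ∎

**The bound in Theorem 3.** Let $M_t$ be the positive operator of the closed form $m_t=(1-t)h+tm$. Then $H\sim_\varepsilon M_t$. From $|m_t-m_s|\le e^{2\varepsilon}|t-s|\min\{m_s,m_t\}$ we also get $M_s\sim_{e^{2\varepsilon}|t-s|}M_t$.

*Location of the spectrum.* For $\delta'>\varepsilon$, let $Z$ be the set of points at logarithmic distance at least $\delta'$ from $\sigma_+(H)$. Since $E_H(\sigma_+(H))=I$, Theorem 2 gives $\|E_{M_t}(Z)\|<1$. So $E_{M_t}(Z)=0$. Letting $\delta'\downarrow\varepsilon$ shows that $\sigma_+(M_t)\subset X_\varepsilon\cup Y_\varepsilon$.

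*Continuity.* The sets $X_\varepsilon$ and $Y_\varepsilon$ are $(\delta-2\varepsilon)$-separated. By Theorem 2, the path $Q_t=E_{M_t}(X_\varepsilon)$ is norm-continuous. It starts at $P=E_H(X)$.

*Reflection.* The self-adjoint unitary $U=2Q_t-I$ commutes with $M_t$. Hence $UHU\sim_\varepsilon M_t$, and so $H\sim_{2\varepsilon}UHU$. Since $E_{UHU}(Y)=UP^\perp U$, Theorem 2 gives
$$
2\|PQ_tP^\perp\|=\|PUP^\perp U\|\le\sin\Theta(2\varepsilon,\delta).
$$
Now apply Lemma 9 and (5). ∎

**The bound in Theorem 4(b).** For $t\in[0,1]$, the spectrum of $A+tV$ lies in the closed $\|V\|$-neighbourhoods of $X$ and $Y$. These are at distance at least $d-2\|V\|>0$. By Theorem 4(a) and (12), the path $Q_t=E_{A+tV}(X')$ is norm-continuous. It starts at $P=E_A(X)$.

The operator $U=2Q_t-I$ commutes with $A+tV$, so
$$UAU=A+t(V-UVU).$$
This is a perturbation of $A$ of norm at most $2\|V\|<d$. Theorem 4(a) gives
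$$2\|PQ_tP^\perp\|=\|E_A(X)E_{UAU}(Y)\|\le\sin(\pi\|V\|/d).$$
Apply Lemma 9 with $\beta=\pi\|V\|/d$. ∎

## 7. The bounds are attained

We work in $L^2(\mathbb R/2\pi\mathbb Z;\mathbb C^2)$. Let $D=-i\,d/dt$, and let $J$ be translation by $\pi$. Then $P=(I+J)/2$ is the projection onto the even frequencies. If a bounded skew-adjoint operator $Z$ anticommutes with $J$, it is off-diagonal with respect to $P$, and therefore
$$\|PZP^\perp\|=\|Z\|.\tag{13}$$

### 7.1 Equality in Theorem 4

Take $d=1$, $X=2\mathbb Z$, $Y=2\mathbb Z+1$ and $A=D$. For $0<v<1$, let $\Phi$ be the function (9), and let $V=-\Phi'$. Then $\|V\|=v$ and $A+V=e^{i\Phi}De^{-i\Phi}$.

The function $\cos\Phi$ commutes with $J$, and $\sin\Phi$ anticommutes with it. By (13),
$$
\|E_A(X)E_{A+V}(Y)\|=\|Pe^{i\Phi}P^\perp\|=\|\sin\Phi\|_\infty=\sin(\pi v/2).
$$
This is equality in (a). For $v<1/2$, (12) shows that it also gives equality in (b). ∎

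### 7.2 Equality in Theorem 2

With $w$ and $u$ from (8), define
$$
p=\frac{b_\varepsilon\sqrt{c_\varepsilon^2-c_\delta^2}\;(1-w^2)}{\psi_\varepsilon'(u)},\qquad
q=\frac{b_\varepsilon\,w'}{b_\delta\,\psi_\varepsilon'(u)},\qquad
W=\begin{pmatrix}p+iu&q\\-q&p-iu\end{pmatrix}.
$$
These functions are holomorphic near the strip $|\operatorname{Im}z|\le\delta/2$. Equation (7), used for $a=\delta$ and for $a=\varepsilon$, gives
$$
(w')^2=b_\delta^2\big[c_\delta^2(1-w^2)^2-w^2\big],\qquad
(1-u^2)\psi_\varepsilon'(u)^2=b_\varepsilon^2\big[c_\varepsilon^2(1-w^2)^2-w^2\big].
$$
Hence $p^2+q^2=1-u^2$, that is, $\det W=1$.

*On the real line,* $p,q,u$ are real, so $W$ is unitary. Also $p>0$, $q(0)=0$ and $p(0)=\cos\Theta$. Translation by $\pi$ fixes $p$ and changes the signs of $q$ and $u$. Viewing $W$ as a multiplication operator, we therefore have
$$JWJ=W^{-1}=W^*.\tag{14}$$

*On the lines $\operatorname{Im}z=\pm\delta/2$,* we have $|w|=1$. So $(1-w^2)/w$ and $w'/w$ are both purely imaginary. It follows that $p$ and $q$ are real multiples of one complex number, and
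$$|p|^2+|q|^2=|p^2+q^2|=|1-u^2|.$$
There $u=\cos(s+i\varepsilon/2)$ for some real $s$, so $|u|^2+|1-u^2|=\cosh\varepsilon$. Thus $\operatorname{tr}W^*W=2\cosh\varepsilon$. Since $\det W=1$, the singular values of $W$ on these lines are $e^{\pm\varepsilon/2}$.

Now let $H=e^{\delta D}$. For periodic functions $\xi$ holomorphic near the strip, $H^{1/2}\xi=\xi(\cdot-i\delta/2)$. Hence, for trigonometric polynomials $\xi$,
$$\|H^{1/2}W^{\pm1}\xi\|\le e^{\varepsilon/2}\|H^{1/2}\xi\| .$$
These polynomials form a core for $H^{1/2}$. So $W^{\pm1}$ preserve $\mathcal D(H^{1/2})$, and the inequality holds on that domain. Consequently
$$H\sim_\varepsilon WHW^*.\tag{15}$$

Take $M=WHW^*$, $X=\{e^{n\delta}:n\text{ even}\}$ and $Y=\{e^{n\delta}:n\text{ odd}\}$. The function $p$ commutes with $J$, while $W-p$ is skew-adjoint and anticommutes with $J$. By (13),
$$
\|E_H(X)E_M(Y)\|=\|PWP^\perp\|=\|W-p\|\ge u(0)=\sin\Theta(\varepsilon,\delta).
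$$
We also have $\sigma_+(H)=\sigma_+(M)=X\cup Y$. With (12), this gives equality in both statements of Theorem 2. ∎

### 7.3 Equality in Theorem 3

Keep $H,X,Y$ from §7.2, but construct $W$ for the parameters $(2\varepsilon,\delta)$. Write $\Theta=\Theta(2\varepsilon,\delta)$.

By (14), $U=WJ$ is a self-adjoint unitary. Since $J$ commutes with $H$, (15) gives $UHU=WHW^*\sim_{2\varepsilon}H$. Define the closed form
$$m[\xi]=\frac{h[\xi]+h[U\xi]}{2\cosh\varepsilon}.$$
Since $(1+e^{\pm2\varepsilon})/(2\cosh\varepsilon)=e^{\pm\varepsilon}$, its operator $M$ satisfies $H\sim_\varepsilon M$. The form is invariant under $U$. So the projection $R=(I+U)/2$ commutes with $Q=E_M(X_\varepsilon)$.

We have $R-P=\frac12(W-I)J$ and $(W-I)^*(W-I)=2-2p$. Hence
$$\|R-P\|^2=\max_{t\in\mathbb R}\frac{1-p(t)}2 .$$
Because $p>0$ and $p(0)=\cos\Theta$, this gives
$$\sin(\Theta/2)\le\|R-P\|<2^{-1/2}.$$
By Section 6, $\|Q-P\|\le\sin(\Theta/2)<2^{-1/2}$.

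Suppose the commuting projections $Q$ and $R$ were different. Then some unit vector $\xi$ would be fixed by one and annihilated by the other. This would give both $\|P\xi\|<2^{-1/2}$ and $\|P^\perp\xi\|<2^{-1/2}$, which is impossible. Hence $Q=R$, and $\|P-Q\|=\sin(\Theta/2)$. ∎
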